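\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dee}{{\rm d}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\bs}{\bar\sigma}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1.}\ }
\allowdisplaybreaks

\begin{document}
\title{Generic and stable type II blow-up for the porous medium equation
with power nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study blow-up for $\partial_tu=\Delta u^m+u^p$ in $\R^N$, where $1<m<p$.
We find an explicit number $N_*(m,p)$ such that all nonconstant radially
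nonincreasing blow-up solutions are of type II if and only if $N\ge N_*$.
For $N>N_*$ each of these solutions develops, with a universal coefficient,
the singularity $|x|^{-2/(p-m)}$ that is optimal for the solvability of the
Cauchy problem. We determine the exact blow-up rate for generic data in this
class, and prove that the rate and the profile are stable under small bounded
perturbations without any symmetry.
\end{abstract}

\section{Introduction}
Let $u$ be the solution to the Cauchy problem
\begin{equation}\tag{P}\label{P}
\left\{\begin{array}{ll}
\partial_tu=\Delta u^m+u^p&\quad\mbox{in}\quad\R^N\times(0,T),\\[3pt]
u(\cdot,0)=\mu&\quad\mbox{in}\quad\R^N,
\end{array}\right.
\end{equation}
where $N\ge1$, $1<m<p$, $\mu$ belongs to the set $L^\infty_+$ of bounded
nonnegative functions, and $T=T(\mu)$ is the maximal time for which $u$ stays
bounded. If $T<\infty$, the blow-up is said to be of \emph{type I} when
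$(T-t)^{1/(p-1)}\|u(t)\|_\infty$ is bounded, and of \emph{type II} otherwise.
This paper shows that, in high dimensions, the typical blow-up of a single
radial bump is of type II, and describes this blow-up precisely.

We write $B_r:=\{x\in\R^N:|x|<r\}$, and denote by $\cD$ the set of nonconstant,
radially symmetric, radially nonincreasing elements of $L^\infty_+$. Set
$$
p_S:=\frac{m(N+2)}{(N-2)_+},\qquad \theta:=\frac{p-m}{2(p-1)},\qquad
b:=\frac{p}{p-m},\qquad \nu:=\frac{m-1}{p-m}.
$$
Then $\nu>0$ and $1+\nu=1/(2\theta)<b$. The model of type I blow-up is a
self-similar solution
\begin{equation}\label{ss}
u(x,t)=(T-t)^{-\frac1{p-1}}f\big(|x|/(T-t)^\theta\big).
\end{equation}

We begin with what is known in the semilinear case.
\begin{itemize}
\item[(A)] Let $m=1$.
\begin{itemize}
\item[(1)] Blow-up is of type I if $p<p_S$ \cite{GK}. For every $p>1$, it is of
type I for solutions of the Dirichlet problem in a bounded convex domain that
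increase in time \cite{FM}.
\item[(2)] Radial type II solutions exist above the Joseph--Lundgren exponent
\cite{HV}. For nonradial type II solutions, see e.g.\ \cite{Co,DMWZ}.
\item[(3)] For $p>p_S$, radial type II blow-up is exceptional. Along the ordered
families of initial data considered in \cite{MM}, it occurs for at most finitely
many values of the parameter.
\end{itemize}
\end{itemize}
For $m>1$ the Giga--Kohn monotonicity formula is not available, and the theory
is less complete.
\begin{itemize}
\item[(B)] Let $1<m<p$.
\begin{itemize}
\item[(1)] If problem~\eqref{P} has a solution in $\R^N\times(0,T)$, then
$\int_{B_\sigma}\mu\,\dee x\le C\sigma^{N-2/(p-m)}$ for $\sigma\in(0,T^\theta)$,
where $C=C(N,m,p)$ \cite{ADi,IMS}. Ishige, Miyake, and Sato \cite{IMS} proved
that, for $p>m+2/N$, the singularity $c|x|^{-2/(p-m)}$ of initial data is
optimal: there is a solution for small $c$, and none for large $c$.
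\item[(2)] If $p<p_S$, there is a solution \eqref{ss} with a positive decreasing
profile $f$ \cite[Chapter~IV]{SGKM}, and radial blow-up is of type I \cite{AS}.
For $N=1$ this profile attracts symmetric, decreasing, compactly supported
solutions \cite{Ga}.
\item[(3)] Solutions of the form \eqref{ss} exist between the Sobolev and the
Joseph--Lundgren exponents \cite{GV}. Iagar and S\'anchez \cite{IS} obtained
solutions of this form for every $p>p_S$.
\end{itemize}
\end{itemize}
These results suggest that typical blow-up is of type I for all exponents, and
we know of no earlier example of type II blow-up for problem~\eqref{P} with
$m>1$. We show that this picture fails for every pair $1<m<p$ once the dimension
is large. Specifically:
\begin{itemize}
\item we find the exact range of $(N,m,p)$ in which all blow-up solutions with
data in $\cD$ are of type II (Theorem~\ref{T1});
\item in the interior of this range, we show that they all end with the optimal
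singularity of (B)-(1), and with the same coefficient (Theorem~\ref{T2});
\item we find the generic blow-up rate, and prove its stability without symmetry
(Theorem~\ref{T3}).
\end{itemize}

The critical dimension is
\begin{equation}\label{Nstar}
N_*:=2b+2\min_{0<k\le\nu}\frac{(k+1)(k+b)}{k}
=\left\{\begin{array}{ll}
6+\dfrac{6m-2}{p-m}+\dfrac{2p}{m-1}&\mbox{if }\ \nu^2\le b,\\[10pt]
2+4b+4\sqrt b&\mbox{if }\ \nu^2\ge b.
\end{array}\right.
\end{equation}
For $N\ge N_*$, set
\begin{gather*}
k_0:=\frac14\Big(N-2-4b-\sqrt{(N-2-4b)^2-16b}\,\Big),\\
\gamma:=\frac1{(p-m)(1+k_0)},\qquad
c_*:=\Big(\frac{2m(N-2b)}{p-m}\Big)^{\frac1{p-m}}.
\end{gather*}
If $N>N_*$, then $0<k_0<\nu$, and so $1/(p-1)<\gamma<1/(p-m)$. In this case the
radial solution $U_M$ of $\Delta U^m+U^p=0$ with $U_M(0)=M>0$ is positive in
$\R^N$, and $c_*|x|^{-2/(p-m)}$ is a singular stationary solution.

\begin{definition}\label{D1}
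Let $N>N_*$, $T=T(\mu)<\infty$, $a_*\in\R^N$, and $L\in(0,\infty]$. We say that
the blow-up of $u$ is quasi-stationary at $a_*$ with coefficient $L$ if the
following hold.
\begin{itemize}
\item[{\rm(1)}] The solution is bounded up to time $T$ outside each neighborhood
of $a_*$, and $u(x,T):=\lim_{t\to T}u(x,t)$ satisfies
$$\lim_{x\to a_*}|x-a_*|^{\frac2{p-m}}u(x,T)=c_*.$$
\item[{\rm(2)}] There are points $a(t)\to a_*$ such that
$$\lim_{(x,t)\to(a_*,T)}\frac{u(x,t)}{U_{\|u(t)\|_\infty}(x-a(t))}=1.$$
\item[{\rm(3)}] $\displaystyle\lim_{t\to T}(T-t)^\gamma\|u(t)\|_\infty=L$.
\end{itemize}
\end{definition}

The letters $C$ and $c$ stand for positive constants that may change from line
to line, and $f\asymp g$ means $cg\le f\le Cg$. The first result identifies
$N_*$ as a sharp threshold.

\begin{theorem}\label{T1}
Let $1<m<p$.
\begin{itemize}
\item[{\rm(1)}] Let $N\ge N_*$. If $\mu\in\cD$ and $T=T(\mu)<\infty$, then
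$$\lim_{t\to T}(T-t)^{\frac1{p-1}}\|u(t)\|_\infty=\infty.$$
\item[{\rm(2)}] Let $1\le N<N_*$. Then there is a smooth positive solution of the
form \eqref{ss} that is strictly decreasing in $|x|$ and strictly increasing in
$t$. In particular, the conclusion of {\rm(1)} fails for some $\mu\in\cD$.
\end{itemize}
\end{theorem}

The next two results describe the singularity above the threshold.

\begin{theorem}\label{T2}
Let $1<m<p$ and $N>N_*$. If $\mu\in\cD$ and $T(\mu)<\infty$, then the blow-up is
quasi-stationary at the origin with some coefficient $L(\mu)\in(0,\infty]$.
\end{theorem}

\begin{theorem}\label{T3}
Let $1<m<p$, $N>N_*$, and $\mu\in\cD$.
\begin{itemize}
\item[{\rm(1)}] Assume that $T(\mu)<\infty$ and $L(\mu)<\infty$. If
$\tilde\mu\in L^\infty_+$ and $\|\tilde\mu-\mu\|_\infty$ is small enough, then
$T(\tilde\mu)<\infty$, and the blow-up is quasi-stationary at some point
$\tilde a_*$ with a finite coefficient. Moreover, $T(\tilde\mu)\to T(\mu)$ and
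$\tilde a_*\to0$ as $\|\tilde\mu-\mu\|_\infty\to0$.
\item[{\rm(2)}] The set $\{s>0:T(s\mu)<\infty\}$ is a half-line, and
$L(s\mu)<\infty$ for all $s$ in an open subset of full measure of this half-line.
\end{itemize}
\end{theorem}

No symmetry or monotonicity is required of $\tilde\mu$. Combining these results
gives the following.

\begin{corollary}\label{C1}
Let $1<m<p$ and $N>N_*$. There is a nonempty relatively open set
${\mathcal O}\subset L^\infty_+$, whose closure contains every $\mu\in\cD$ with
$T(\mu)<\infty$, with the following property. For $\mu\in{\mathcal O}$ the
solution blows up at a single point $a_*$, and for some $L\in(0,\infty)$,
$$
\|u(t)\|_\infty\sim L(T-t)^{-\gamma}\ \ (t\to T),\qquad
u(x,T)\sim c_*|x-a_*|^{-\frac2{p-m}}\ \ (x\to a_*).
$$
\end{corollary}

\begin{remark}
{\rm(1)} For $\partial_tu=\Delta u^2+u^4$ we have $N_*=19$, and
$\gamma=1/(7-\sqrt{17})>1/3$ when $N=20$. The infimum of $N_*$ over $1<m<p$ is
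$8+4\sqrt3$, so the phenomenon first appears in dimension $15$. For fixed $p$ we
have $N_*\to\infty$ as $m\to1$, which is consistent with {\rm(A)}.
\smallskip\newline
{\rm(2)} For $N\ge N_*$, Theorem~{\rm\ref{T1}} excludes profiles $f\in\cD$ in
\eqref{ss}. It does not exclude nonmonotone profiles; compare {\rm(B)-(3)}.
\smallskip\newline
{\rm(3)} We do not determine the rate when $N=N_*$, or the faster rates in the
exceptional case $L(\mu)=\infty$.
\end{remark}

All proofs use the unknown $w=u^{-(p-m)}$. Theorem~\ref{T1} rests on a Riccati
equation for self-similar profiles, from which $N_*$ can be read off. We combine
it with a gradient bound in the spirit of \cite{FM} and a standard zero number
argument. The deduction of type II blow-up from the absence of profiles has a
precedent in the equivariant harmonic map flow \cite{BW}. For that flow, type II
blow-up that is stable in the equivariant class was constructed in \cite{GIN}.

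The exponent $\gamma$ is the one given formally by the matching procedure of
\cite{HV} for the mode of time translation. When $m=1$ this mode never produces
a type II rate. Our proofs use no spectral decomposition in time. An elliptic
estimate shows that $w(t)$ is close to a stationary solution at all scales if
$\partial_tu/u^p$ is small. Conversely, this closeness provides barriers that
keep $\partial_tu/u^p$ small. The foliation by stationary solutions
\cite{JL,SGKM} plays the role of the Hardt--Simon foliation \cite{HS}, and the
elliptic estimate is motivated by the theorem of Edelen and Spolaor \cite{ES} on
minimal surfaces near quadratic cones.

Section~2 contains the proof of Theorem~\ref{T1}. Section~3 develops the local
theory near stationary solutions, without symmetry. Theorems~\ref{T2} and
\ref{T3} are proved in Sections~4 and 5, and Corollary~\ref{C1} at the end of
Section~5.

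\section{Proof of Theorem~\ref{T1}}
Solutions are understood in the sense of distributions, as in
\cite[Definition~1.1]{IMS}. We use the following standard facts (see
\cite{Di,Li,SGKM,V}).
\begin{itemize}
\item[(F1)] Bounded solutions are unique and obey the comparison principle, both
in $\R^N$ and outside a ball. If $T<\infty$, then
$\|u(t)\|_\infty\ge((p-1)(T-t))^{-1/(p-1)}$.
\item[(F2)] Solutions that are uniformly bounded in a cylinder are equicontinuous
away from its parabolic boundary. If they are also uniformly positive, then all
their derivatives are uniformly bounded there.
\item[(F3)] If $\mu\ge c$ in $B_{3R}$, then comparison with a Barenblatt solution
gives a positive lower bound for $u$ in $\overline{B_{2R}}$ on bounded time
intervals.
\item[(F4)] Let $\mu\in\cD$ and $T'<T(\mu)$. As $\tilde\mu\to\mu$ in
$L^\infty_+$, the corresponding solutions are eventually uniformly bounded in
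$\R^N\times(0,T']$ and converge to $u$ locally uniformly there.
\end{itemize}
To see (F4), note that the radially nonincreasing solutions with data
$(\mu\pm\epsilon)_+$ converge to $u$ by (F1) and (F2), and that they attain their
maxima at the origin. The general case follows by comparison.

Set $w:=u^{-(p-m)}$. From now on we multiply the space variable by
$\sqrt{(p-m)/m}$ and the time variable by $p-m$, keeping the names $x$, $t$, $T$.
Where $u>0$, the equation becomes
\begin{equation}\label{w}
w^\nu\partial_tw=F[w]:=\Delta w-bP[w]-1,\qquad P[w]:=\frac{|\nabla w|^2}{w}.
\end{equation}
Blow-up of $u$ means vanishing of $w$. The equation and the quantities $F$ and
$P$ are invariant under
\begin{equation}\label{scale}
w\mapsto\rho^{-2}w\big(x_0+\rho x,\,t_0+\rho^{2(1+\nu)}t\big).
\end{equation}
Set
$$n:=N-2b,\qquad Q(k):=2(k+1)(k+b)-nk.$$
By \eqref{Nstar}, $N<N_*$ if and only if $Q>0$ on $[0,\nu]$. If $N\ge N_*$, then
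$k_0$ is the smallest zero of $Q$ and $0<k_0\le\nu$. If $N>N_*$, then $k_0<\nu$
and $Q'(k_0)<0$. When $n>0$, the function $W_0(x):=|x|^2/(2n)$ satisfies
$F[W_0]=0$ for $x\ne0$. It corresponds to $c_*|x|^{-2/(p-m)}$ in the original
variables.

For $h\in[0,1]$, let $V=V_h(r)$, $r=|x|$, be the smooth radial solution of
\begin{equation}\label{V}
F[V]=-hV^\nu J,\qquad J:=V-\tfrac12rV',\qquad V(0)=1.
\end{equation}
Then $V_1\equiv1$, and $V_0$ is stationary. For $h>0$, the function
$\ell V_h(|x|/\sqrt\ell)$ with $\ell^{1+\nu}=(1+\nu)h(T-t)$ is a self-similar
solution of \eqref{w}. Let $h<1$, and set
$$
g:=\frac{V'}r,\qquad\sigma:=\frac{rV'}V,\qquad\bs:=2-\sigma,\qquad
Z:=\frac h2r^2V^\nu .
$$
Since $g(0)=(1-h)/N>0$, there is a maximal interval $(0,R_h)$ on which
$0<\sigma<2$. If $R_h<\infty$, then $V$ continues smoothly past $R_h$ and
$\sigma(R_h)\in\{0,2\}$. A dot denotes $r\,\dee/\dee r$. Define $\kappa$ on
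$[0,R_h)$ by $\dot g=\kappa\bs g$, so that $\kappa(0)=0$. Since $\sigma=r^2g/V$
and $J=V\bs/2$, we have
\begin{equation}\label{sys}
\dot\sigma=(1+\kappa)\sigma\bs,\qquad\dot J=-\kappa\sigma J,\qquad
1+F[V]=g\big(n+(b+\kappa)\bs\big).
\end{equation}
By \eqref{V}, $\dot F=(\nu-\kappa)\sigma F=-(\nu-\kappa)Zg\bs$. Differentiating
the last identity in \eqref{sys} and dividing by $g\bs$, we obtain the Riccati
equation
\begin{equation}\label{ric}
\dot\kappa=E(\kappa,\bs)+(\kappa-\nu)Z,\qquad
E(k,\bs):=Q(k)-(b+k)(1+2k)\bs.
\end{equation}
The coefficient of $k^2$ in $E$ is $2-2\bs$. We note two consequences.

If $h=0$, then \eqref{ric} reads $\dot\kappa=b\sigma+e(r)\kappa$ with $e$
continuous and $e(0)=-N$. Variation of constants gives
\begin{equation}\label{kpos}
\kappa>0\ \mbox{ in }(0,R_0)\quad\mbox{if }h=0.
\end{equation}
If $N\ge N_*$, then $\dot\kappa<0$ wherever $\kappa=k_0$. Hence $\kappa<k_0$, and
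$\dot{\bs}\ge-2(1+k_0)\bs$. Thus
\begin{equation}\label{kup}
\kappa<k_0\ \mbox{ in }(0,R_h),\ \mbox{ and }\sigma(R_h)=0\mbox{ when }R_h<\infty,
\quad\mbox{if }N\ge N_*.
\end{equation}

\begin{proposition}\label{Pode}
{\rm(1)} If $N\ge N_*$, then $R_h<\infty$ and $V_h'(R_h)=0$ for all $h\in(0,1)$.
\newline
{\rm(2)} If $N<N_*$, then $R_h=\infty$ for some $h\in(0,1)$.
\end{proposition}
\begin{proof}
\step1 Let $N\ge N_*$ and $h\in(0,1)$, and suppose that $R_h=\infty$. Then
$Z\to\infty$. Since $E(k_0,\bs)<0$ and $k_0\le\nu$, we have
$\dot\kappa\le-(Z-C)(k_0-\kappa)$ whenever $-2\le\kappa<k_0$. Therefore
$\kappa\le-2$ for large $r$, and $\sigma\to0$ by \eqref{sys}. For large $r$,
\eqref{ric} now yields
$$\dot\kappa\le-\kappa^2+(C-Z)|\kappa|\le-\kappa^2.$$
So $\kappa$ becomes infinite at a finite radius, which is impossible. In view of
\eqref{kup}, this proves (1).

\step2 Let $N<N_*$. For $i=0,2$, let $H_i$ be the set of $h\in[0,1)$ with
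$R_h<\infty$ and $\sigma(R_h)=i$. For such $h$ we have $\sigma'(R_h)\ne0$.
Otherwise, by \eqref{V}, $V$ would have the same Cauchy data at $R_h$ as a
constant solution of the equation (if $i=0$) or as the solution $W_0$ (if $i=2$),
contrary to uniqueness. Thus $H_0$ and $H_2$ are disjoint and relatively open. It
suffices to show that both meet $(0,1)$.

As $h\to1$, we have $\sigma\to0$ locally uniformly, and $Ng/(1-h)$ tends to the
solution of
$$y''+\Big(\frac{N+1}r-\frac r2\Big)y'+\nu y=0,\qquad y(0)=1.$$
This is Kummer's function $M(-\nu,N/2+1,r^2/4)$, which changes sign because
$\nu>0$. Hence $h\in H_0$ for $h$ close to $1$.

If $R_0<\infty$, then $0\in H_2$ by \eqref{sys} and \eqref{kpos}, and we are done.
Let $R_0=\infty$. Then $\bs\to0$ for $h=0$. Choose $\epsilon>0$ such that
$E(k,\bs)\ge\epsilon$ for $0\le k\le\nu$ and $0\le\bs\le\epsilon$. By \eqref{ric}
and \eqref{kpos} there is $r_1$ at which $\bs<\epsilon$ and $\kappa>\nu$. For
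small $h>0$ we have $R_h>r_1$, and the same inequalities hold at $r_1$. By
\eqref{sys} and \eqref{ric} they persist on $(r_1,R_h)$. If $R_h=\infty$, then
$\bs\to0$ and $Z\to\infty$, so $\dot\kappa\ge\epsilon+(\kappa-\nu)^2$ for large
$r$. This is impossible. Hence $h\in H_2$.
\end{proof}

Let $\mu\in\cD$ and $T=T(\mu)<\infty$. Fix $R>0$ such that $\mu\ge c$ in $B_{3R}$.
Then $w$ is smooth and bounded in $\overline{B_{2R}}\times(0,T)$. By (F1),
$\lambda(t):=w(0,t)$ satisfies
\begin{equation}\label{lam}
\lambda(t)^{1+\nu}\le(1+\nu)(T-t).
\end{equation}

\begin{lemma}\label{Lgrad}
There is $c>0$ such that $\partial_rw\ge cr$ in $\overline{B_R}\times[T/2,T)$.
In particular, $u$ is bounded outside each neighborhood of the origin.
\end{lemma}
\begin{proof}
Let $\Delta':=\partial_r^2+(N+1)r^{-1}\partial_r$ be the radial Laplacian of
$\R^{N+2}$. The function $g:=r^{-1}\partial_rw\ge0$ satisfies
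$$
w^\nu\partial_tg=\Delta'g-(2b+\nu)\frac{rg}w\partial_rg
+\frac gw\big(\nu-(\nu N+2b)g\big)+b(1+\nu)\frac{r^2g^3}{w^2}.
$$
If $g$ vanished at a point where $u>0$, the strong maximum principle would make
$u(t)$ constant on its positivity set for all earlier $t$. By continuity $u(t)$
would be constant in $\R^N$, and so would $\mu$. Thus $g>0$.

Let $\chi$ be the first Dirichlet eigenfunction of $-\Delta'$ in $\{r<2R\}$, with
$\chi(0)=1$ and eigenvalue $\Lambda_1$. Take $M$ such that
$Ms^\nu+\nu/(2s)>\Lambda_1$ for all $s>0$. Take $\epsilon>0$ such that
$(\nu N+2b)\epsilon\le\nu/2$ and $g(\cdot,T/2)>\epsilon$ on $[0,2R]$. At a first
contact of $g$ with $\epsilon e^{-Mt}\chi$ after time $T/2$, we would have $r<2R$,
$\partial_rg\le0$, and hence $-Mw^\nu\ge-\Lambda_1+\nu/(2w)$. This is false, so
$g>\epsilon e^{-Mt}\chi$ for $t\ge T/2$.
\end{proof}

We also need the zero number theorem \cite{An,CP}. Let $d$ be a smooth radial
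solution of a linear parabolic equation with smooth radial coefficients in a ball,
and assume that $d\ne0$ on the lateral boundary. Then the number of zeros of $d$
along a radius is finite and nonincreasing in time, and it drops across every time
at which $d$ vanishes at the center. (A change of the radial variable and
multiplication by a positive function reduce the equation, locally in time, to the
form $\partial_td=\Delta d+q(r,t)d$ treated in \cite{CP}.)

\begin{proof}[Proof of Theorem~\ref{T1}]
Assertion (2) follows from Proposition~\ref{Pode}-(2), because $0<\sigma<2$ means
that $V'>0$ and $J>0$. To prove (1), set
$$\varphi(y,s):=(T-t)^{-2\theta}w((T-t)^\theta y,t),\qquad s:=-\log(T-t).$$
By \eqref{lam}, $\varphi(0,s)\le a_1:=(1+\nu)^{2\theta}$. For $a\in(0,a_1]$, the
function $V^a(y):=aV_h(y/\sqrt a)$ with $h=2\theta a^{1+\nu}$ is a stationary
solution of the equation for $\varphi$. By Proposition~\ref{Pode}-(1) it has a
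critical point $y_a>0$; for $a=a_1$ we take $y_a=1$.

For large $s$, the difference $d:=\varphi-V^a$ solves a linear parabolic equation
near $[0,y_a]$, and $\partial_yd(y_a,s)>0$. Let ${\mathcal Z}(s)$ be the number of
zeros of $d(\cdot,s)$ in $[0,y_a)$, increased by one if $d(y_a,s)\le0$. Near a time
at which $d(y_a,s)\ne0$, this is the zero number on $[0,y_a]$ plus a constant. Near
a time at which $d(y_a,s)=0$, it is the zero number on $[0,y_a+\epsilon]$ for a
small $\epsilon>0$, and $d(y_a+\epsilon,s)>0$. So ${\mathcal Z}$ is finite and
nonincreasing, and it drops whenever $\varphi(0,s)=a$. Consequently, for each $a$
we have $\varphi(0,s)\ne a$ for large $s$. It follows that $\varphi(0,s)$ has a
limit $a\in[0,a_1]$.

Suppose that $a>0$. By (F2), a sequence of time translates of $\varphi^{-1/(p-m)}$
converges locally uniformly. The corresponding limit $\varphi_\infty$ satisfies
$\varphi_\infty(0,s)=a$ for all $s$. Where it is finite, it is a smooth solution,
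and $\partial_y\varphi_\infty\ge cy$ by Lemma~\ref{Lgrad}. If
$\varphi_\infty(y_1,s_1)$ were finite and different from $V^a(y_1)$ for some
$y_1\le y_a$, the zero number of the difference on $[0,y_1]$ would drop at every
time near $s_1$. This is impossible. By continuity, $\varphi_\infty=V^a$ on
$[0,y_a]$, which contradicts $(V^a)'(y_a)=0$. Hence $a=0$, and (1) follows.
\end{proof}

\section{Estimates of solutions near stationary solutions}
From now on $N>N_*$. No symmetry of $w$ is assumed in this section. Set
$W:=V_0$ and $W_\lambda(x):=\lambda W(|x|/\sqrt\lambda)$ for $\lambda>0$. These
functions correspond to the solutions $U_M$.

\begin{lemma}\label{Lst}
The function $W$ is defined in $\R^N$, $1/N\le W'/r<1/n$, and
\begin{equation}\label{Winf}
\sum_{i=0}^2|x|^{i-2}|\nabla^i(W-W_0)|\to0\quad\mbox{as }|x|\to\infty.
\end{equation}
Moreover, $P[W]=\hat P(W)$, $\kappa=\hat\kappa(W)$, and $J=\hat J(W)$, where
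$\hat P$, $\hat\kappa$, $\hat J$ are smooth in $[1,\infty)$. For some $\omega>0$
and $J_\infty>0$,
\begin{gather}
0\le\hat P<2/n,\qquad0\le\hat\kappa<k_0,\qquad
s\hat J'=-\hat\kappa\hat J,\qquad|s\hat P'|\le C,\label{st1}\\
\big|\log(s^{k_0}\hat J/J_\infty)\big|+|\hat\kappa-k_0|+|s\hat\kappa'|
\le Cs^{-\omega},\label{st2}\\
\hat\kappa=\hat P\,\big[(\hat\kappa+1)(\hat\kappa+b)-s\hat\kappa'\big].\label{st3}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{kpos} and \eqref{kup}, we have $0<\kappa<k_0$ for $r>0$, $\sigma$ is
increasing, and $R_0=\infty$. By \eqref{sys}, $\bs$ decays like a negative power of
$r$. So does $k_0-\kappa$, because \eqref{ric} gives
$\dot\kappa\ge|Q'(k_0)|(k_0-\kappa)-C\bs$. The function $g$ is increasing, and
$$
g=\frac1{n+(b+\kappa)\bs},\qquad W=\frac{r^2g}\sigma,\qquad
W''=g(1+\kappa\bs),\qquad P[W]=g\sigma.
$$
Since $W$ is a smooth function of $r^2$ with positive derivative, we may use $s=W$
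as the variable, and $s\,\dee/\dee s=\sigma^{-1}r\,\dee/\dee r$. The assertions now
follow from \eqref{sys} and \eqref{ric}. In particular, \eqref{st3} is \eqref{ric}
with $Z=0$.
\end{proof}

Thus $W_\lambda\asymp\lambda+|x|^2$,
$\partial_\lambda W_\lambda=\hat J(W_\lambda/\lambda)\asymp(\lambda/W_\lambda)^{k_0}$,
and $W_\lambda$ decreases to $W_0$ as $\lambda\to0$. Fix $k\in(k_0,\nu)$ and
$\bar P>2/n$ such that
\begin{equation}\label{kP}
k-\bar P(k+1)(k+b)>0,\qquad1-\bar P(2k+1+b)>0.
\end{equation}
This is possible, since for $\bar P=2/n$ the two quantities equal $-Q(k)/n$ and
$-Q'(k)/n$.

The linearization of $F$ is
$F'[v]z=\Delta z-2bv^{-1}\nabla v\cdot\nabla z+bv^{-1}P[v]z$. If $Y_i$ is a
spherical harmonic of degree $i$, then
\begin{equation}\label{ind}
F'[W_0](r^sY_i)=\big(I(s)-i(i+N-2)\big)r^{s-2}Y_i,\qquad I(s):=2Q(-s/2).
\end{equation}
The function $I$ is increasing in $[0,\infty)$, $I(1)=N-1$, and $I(2)=2N-4b$. Fix
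$\delta_0\in(0,\nu-k]$ such that $I(2+2\delta_0)<2N$.

Let $A:=\{1\le|x|\le2\}$. Let $v\in C^2(\overline{B_2})$ be positive, and let
$a\in\overline{B_{1/2}}$ be a critical point of $v$ with $\lambda:=v(a)\le1$. Set
$$
z:=v-W_\lambda(\cdot-a),\quad\varrho:=(\lambda+|x-a|^2)^{1/2},\quad
[z]_\beta:=\sup_{B_2}\varrho^{-2-2\beta}\big(|z|+\varrho|\nabla z|\big).
$$

\begin{lemma}\label{Lell}
There are $\eta_0,C>0$, depending only on $N,m,p$, such that the following hold
whenever $[z]_0\le\eta_0$.
\begin{itemize}
\item[{\rm(1)}] $[z]_\beta\le C\sup_{B_2}\varrho^{-2\beta}|F[v]|+C\|z\|_{C^1(A)}$
for $\beta\in\{0,\delta_0\}$.
\item[{\rm(2)}] $|a|+\lambda+[z]_0\to0$ as
$\sup_{B_2}|F[v]|+\|v-W_0\|_{C^1(A)}\to0$, uniformly in $v$.
\end{itemize}
\end{lemma}
\begin{proof}
\step1 We claim that a solution $z$ of $F'[W_\ell]z=0$ with
$|z|\le(\ell+|x|^2)^{1+\beta}$ vanishes identically in each of the following cases:
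(i) $\ell=0$ and $z$ is defined in $\R^N\setminus\{0\}$; (ii) $\ell>0$, $z$ is
defined in $\R^N$, $z(0)=0$, and $\nabla z(0)=0$.

Let $z_i(r)$ be the coefficient of a spherical harmonic of degree $i$. In case (i),
$z_i$ is a combination of two powers of $r$ determined by \eqref{ind}. Neither
exponent equals $2+2\beta$, because $N-1<I(2+2\beta)<2N$. So $z_i=0$.

In case (ii) we rescale so that $\ell=1$. Then $z_i$ is a multiple of the regular
solution $y\sim r^i$ $(r\to0)$ of
$$r^2y''+(N-1-2b\sigma)ry'+\big(b\sigma^2-i(i+N-2)\big)y=0.$$
The conditions at the origin give $z_0=z_1=0$. Let $i\ge2$. Since $W'>0$ solves
this equation for $i=1$,
$$
\big(r^{N-1}W^{-2b}(W'y'-W''y)\big)'=\big(i(i+N-2)-N+1\big)r^{N-3}W^{-2b}W'y.
$$
Hence $y>0$ and $q:=ry'/y\ge rW''/W'\ge1$. Take $s_1>2+2\beta$ with $I(s_1)<2N$.
For large $r$, as long as $q\le s_1$, we have $\dot q=i(i+N-2)-I(q)+o(1)\ge c$.
Thus $q\ge s_1$ eventually, and the growth bound forces $z_i=0$.

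\step2 Let $L_0:=F'[W_\lambda(\cdot-a)]$. Taylor's formula gives
$|F[v]-L_0z|\le C[z]_0[z]_\beta\,\varrho^{2\beta}$. So (1) follows, for small
$\eta_0$, from the linear estimate
\begin{equation}\label{lin}
[z]_\beta\le C\sup_{B_2}\varrho^{-2\beta}|L_0z|+C\|z\|_{C^1(A)}
\quad\mbox{if }z(a)=0,\ \nabla z(a)=0.
\end{equation}
By interior estimates on balls of radius $\varrho/4$, it is enough to bound
$\sup\varrho^{-2-2\beta}|z|$. If this fails, there are $z_j$, $a_j$, $\lambda_j$
for which this supremum equals $1$ while the right-hand side of \eqref{lin} tends
to $0$. For large $j$ the supremum is attained at a point of $B_1$. Let $\rho_j$ be
the value of $\varrho$ at that point.

Along a subsequence, $\lambda_j/\rho_j^2\to\ell\in[0,1]$, and
$\rho_j^{-2-2\beta}z_j(a_j+\rho_jx)$ converges in $C^1_{\rm loc}$ (away from the
origin if $\ell=0$). The limit $z$ is a nonzero solution of $F'[W_\ell]z=0$ with
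$|z|\le(\ell+|x|^2)^{1+\beta}$. If $\rho_j\to0$, this contradicts Step~1. If
$\rho_j$ has a positive limit, then $z$ vanishes on an annulus, and hence
everywhere by analyticity. This proves \eqref{lin}.

\step3 Consider a sequence $v_j$ with
$\sup|F[v_j]|+\|v_j-W_0\|_{C^1(A)}\to0$, $a_j\to a$, and $\lambda_j\to\lambda$.
Since $\Delta v_j$ is bounded, a subsequence converges in $C^1_{\rm loc}(B_2)$ to a
function $v\asymp\lambda+|x-a|^2$. It solves $F[v]=0$ in $B_2\setminus\{a\}$, so it
is analytic there, and it equals $W_0$ in the interior of $A$. Therefore $v=W_0$,
which forces $a=0$ and $\lambda=0$. Hence $\|z_j\|_{C^1(A)}\to0$, and (2) follows
from (1).
\end{proof}

\begin{definition}
A smooth positive solution $w$ of \eqref{w} in $\overline{B_2}\times[t_0,t_1)$ is
called $\epsilon$-admissible on $[t_0,t_1)$ if
$\|w(t)-W_0\|_{C^2(A)}\le\epsilon$ for $t\in[t_0,t_1)$ and, for some
$\ell\in(0,\epsilon]$,
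$$
\sum_{i=0}^2(\ell+|x|^2)^{\frac i2-1}|\nabla^i(w(t_0)-W_\ell)|\le\epsilon
\quad\mbox{in }B_2.
$$
\end{definition}

For such a solution we write $P=P[w]$, $F=F[w]$, and
$\lambda(t):=\min_{\overline{B_2}}w(t)$. Then $\cL\partial_tw=0$, where
$$
\cL z:=w^\nu\partial_tz-\Delta z+2b\frac{\nabla w\cdot\nabla z}w-\frac{bP-\nu F}wz.
$$
Let $G=G(s,t)>0$ and $q:=-s\partial_sG/G$. The chain rule and \eqref{w} give, at
$s=w$,
\begin{equation}\label{LG}
\frac wG\,\cL[G(w,t)]
=w^{1+\nu}\frac{\partial_tG}G+q-P\big[(q+1)(q+b)-s\partial_sq\big]+\nu F.
\end{equation}

\begin{proposition}\label{Ptrap}
For any $\lambda_0\in(0,1)$ there is $\epsilon>0$ with the following property. If
$w$ is $\epsilon$-admissible on $[t_0,t_1)$, then for each $t\in[t_0,t_1)$ the
function $w(t)$ has a minimum point $a(t)\in B_{1/4}$ such that, in $B_2$,
\begin{gather}
\lambda(t)\le\lambda_0,\qquad P\le\bar P,\qquad
w\asymp\lambda(t)+|x-a(t)|^2,\label{tr1}\\
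|\partial_tw|\le Cw^{-k},\qquad
\Big|\frac w{W_{\lambda(t)}(x-a(t))}-1\Big|
+\Big|P-\hat P\Big(\frac w{\lambda(t)}\Big)\Big|+|F|\le Cw^{\delta_0}.\label{tr2}
\end{gather}
The constants in \eqref{tr1} depend only on $N,m,p$. The constant in \eqref{tr2}
depends also on $\ell$.
\end{proposition}
\begin{proof}
Let $t_0=0$. Fix $\eta\in(0,\eta_0]$ so small that
$\nu\eta\le k-\bar P(k+1)(k+b)$, and that $[z]_0\le\eta$ implies $P[v]\le\bar P$
and $v\asymp\varrho^2$. Call a time $t$ \emph{good} if $|F|\le\eta$ at time $t$
and $v=w(t)$ has a minimum point $a\in\overline{B_{1/2}}$ with $\lambda\le1$ and
$[z]_0\le\eta$. The set of good times is closed in $[0,t_1)$.

\step1 Assume that all times in $[0,t']$ are good. We show that $|F|\le C\epsilon$
on this interval, with $C=C(N,m,p)$. By \eqref{LG}, $\cL w^{-k}\ge0$. For $\tau>0$
set
$$
X:=\frac{s^{1+\nu}}{(1+\nu)\bar P\,(t+\tau)},\qquad
G_\tau(s,t):=\frac{s^{-k}}{t+\tau}\exp\Big(-\frac X{1+\nu}\Big).
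$$
For this function, $q=k+X$, $s\partial_sq=(1+\nu)X$, and
$s^{1+\nu}\partial_tG_\tau/G_\tau=\bar PX^2-(1+\nu)\bar PX$. The bracket in
\eqref{LG} is positive because $b>1+\nu$. Replacing $P$ by $\bar P$ and using
\eqref{kP}, we get
$$
\frac w{G_\tau}\cL[G_\tau(w,t)]
\ge k-\bar P(k+1)(k+b)+X\big(1-\bar P(2k+1+b)\big)-\nu\eta\ge0.
$$
Let $\alpha:=(\nu-k)/(1+\nu)\in(0,1)$. By homogeneity in $(t,s^{1+\nu})$,
$$
G(s,t):=\int_0^\infty\tau^{-\alpha}G_\tau(s,t)\,\dee\tau
\asymp s^{-k}(t+s^{1+\nu})^{-\alpha}.
$$
In particular, $G(s,0)\asymp s^{-\nu}$ and $G\le Cs^{-\nu}$. Admissibility gives
$|\partial_tw|\le C\epsilon w^{-\nu}$ on the parabolic boundary, and $w\asymp1$ on
$\partial B_2$. The maximum principle yields
$$|\partial_tw|\le C\epsilon\big(G(w,t)+w^{-k}\big)\le C\epsilon w^{-\nu},$$
that is, $|F|\le C\epsilon$.

\step2 Suppose that $v$ is within $\epsilon'$ of $W_{\ell'}(\cdot-a')$ in the norm
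$[\,\cdot\,]_0$ formed with $\ell'$ and $a'$, where $\epsilon'$, $\ell'$, and
$|a'|$ are small. Since $W_{\ell'}\ge\ell'+|x|^2/(2N)$, every minimum point $a$ of
$v$ satisfies $|a-a'|^2+|v(a)-\ell'|\le C\epsilon'\ell'$. Hence
$[z]_0\le C\sqrt{\epsilon'}$ with respect to $a$.

This shows that $t=0$ is good if $\epsilon$ is small. If all times in $[0,t']$ are
good, then by Step~1 and Lemma~\ref{Lell}-(2) the quantity
$\sup|F|+|a|+\lambda+[z]_0$ tends to $0$ with $\epsilon$, uniformly on $[0,t']$.
By continuity and the preceding observation, the times slightly larger than $t'$
are good. Thus, for small $\epsilon$, all times are good and \eqref{tr1} holds.

\step3 On the parabolic boundary, $|\partial_tw|\le C\ell^{k-\nu}w^{-k}$. Since
$\cL w^{-k}\ge0$, this holds everywhere. Hence
$|F|\le Cw^{\nu-k}\le Cw^{\delta_0}$, and Lemma~\ref{Lell}-(1) gives
$[z]_{\delta_0}\le C$. Together with $|s\hat P'|\le C$, this proves \eqref{tr2}.
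\end{proof}

The next proposition improves the exponent $k$ to the sharp value $k_0$.

\begin{proposition}\label{Pfine}
There is $\epsilon_0=\epsilon_0(N,m,p)>0$ such that every solution that is
$\epsilon_0$-admissible on $[t_0,t_1)$ satisfies \eqref{tr1}, \eqref{tr2}, and the
following, with constants depending only on $N,m,p,\ell$.
\begin{itemize}
\item[{\rm(1)}] There is a function $\underline z\asymp w^{-k_0}$, of class
$W^{2,1}_\infty$ in $B_2\times(t_0,t')$ for each $t'<t_1$, such that
$\cL\underline z\le-c$ a.e.
\item[{\rm(2)}] $|\partial_tw|\le Cw^{-k_0}$.
\item[{\rm(3)}] Assume that $t_1<\infty$ and $\lambda(t)\to0$ as $t\to t_1$. Then
there is $a_*$ such that
\begin{equation}\label{astar}
\lambda(t)+|a(t)-a_*|^2\le C(t_1-t)^{\frac1{1+k_0}},
\end{equation}
and the limit $K_*:=\lim_{t\to t_1}\lambda(t)^{1+k_0}/(t_1-t)\in[0,\infty)$ exists.
If $K_*>0$, then $-\partial_tw\to\infty$ as $(x,t)\to(a_*,t_1)$.
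\end{itemize}
\end{proposition}
\begin{proof}
\step1 We construct an approximate solution of $\cL z=0$. The function $\lambda$ is
locally Lipschitz, and $\lambda'(t)=\partial_tw(a(t),t)$ a.e. Hence
$|\lambda'|\le C\lambda^{-k}$. Fix $\zeta\in(0,1)$ with $(1+k)/(1-\zeta)<1+\nu$. Let
$\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For
$\lambda=\lambda(t)\le s\le C$, set
$$
\Gamma(s,t):=s^{-k_0}\exp\Big(\chi\Big(\frac s{\lambda^{1-\zeta}}\Big)
\phi\Big(\frac s\lambda\Big)\Big),\qquad
\phi(s):=\log\frac{s^{k_0}\hat J(s)}{J_\infty},
$$
and let $q:=-s\partial_s\Gamma/\Gamma$. Then $\Gamma\asymp s^{-k_0}$ and
$\Gamma(\lambda,t)=\lambda^{-k_0}/J_\infty$.

If $s\le\lambda^{1-\zeta}$, then $q=\hat\kappa(s/\lambda)$. Otherwise
$\lambda/s\le\lambda^\zeta\le s^\zeta$. In that case \eqref{st2} shows that
$q-\hat\kappa(s/\lambda)$ and its derivative with respect to $\log s$ are
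$O(\lambda^{\zeta\omega})$. We fix $\lambda_0$ so small that $q\le k$, and take
$\epsilon_0$ from Proposition~\ref{Ptrap}. Furthermore, $\partial_t\Gamma=0$ unless
$s\le2\lambda^{1-\zeta}$, in which case
$$
s^{1+\nu}\frac{|\partial_t\Gamma|}\Gamma\le Cs^{1+\nu}\lambda^{-1-k}
\le Cs^{1+\nu-\frac{1+k}{1-\zeta}}.
$$
From now on $\Gamma$ stands for $\Gamma(w,t)$. By \eqref{LG}, \eqref{st3}, and
\eqref{tr2}, there is $\delta\in(0,1)$ such that
\begin{equation}\label{LGam}
|\cL\Gamma|\le C_0w^{\delta-1}\Gamma\quad\mbox{a.e.}
\end{equation}
The functions below are locally of class $W^{2,1}_\infty$. We use the maximum
principle and the Harnack inequality for strong solutions \cite[Chapter~VII]{Li}.

\step2 We have $\cL(\Gamma K)=\Gamma\cA K+K\cL\Gamma$, where
$$\cA:=w^\nu\partial_t-\Delta+2(b+q)\frac{\nabla w}w\cdot\nabla.$$
By \eqref{w}, \eqref{kP}, and $q\le k$,
\begin{equation}\label{Aw}
\cA w^\delta=-\delta w^{\delta-1}\big(1-P(2q+1+b-\delta)\big)\le-c_0w^{\delta-1}.
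\end{equation}
Let $M:=(C_0+1)/c_0$. Then $\underline z:=\Gamma\exp(Mw^\delta)$ satisfies
$\cL\underline z\le-w^{\delta-1}\underline z$, which gives (1). Similarly,
$\Gamma(1-Mw^\delta)$ is a supersolution comparable to $w^{-k_0}$ in the set
$\{Mw^\delta<1/2\}$. Outside this set, and on the parabolic boundary, \eqref{tr2}
gives $|\partial_tw|\le C$. The maximum principle proves (2).

\step3 Under the assumptions of (3), for $t<t'<t_1$ we deduce from (2) that
$$w(a(t'),t)^{1+k_0}\le\lambda(t')^{1+k_0}+C(t'-t).$$
By \eqref{tr1}, $a(t)$ has a limit $a_*$, and \eqref{astar} holds. The function
$K:=-\partial_tw/\Gamma$ is bounded, and $|\cA K|\le Cw^{\delta-1}$ by
\eqref{LGam}. Let $K_-\le K_+$ be its lower and upper limits at $(a_*,t_1)$.
Suppose that $D:=K_+-K_->0$.

Apply \eqref{scale} at $(a_*,t_1)$, and let $\rho\to0$. Fix $S\ge1$, to be
specified below. Since $k_0<\nu$, \eqref{tr1} and \eqref{astar} show that the
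rescaled solution satisfies $w\le C$ in $B_2\times[-2S,0)$ and $w\ge c$ in
$(B_2\setminus B_{1/2})\times[-2S,0)$ for small $\rho$. These constants do not
depend on $S$. Inequality \eqref{Aw} is scale invariant, while in this cylinder
$$|\cA K|\le C\rho^{2\delta}w^{\delta-1},\qquad K_--o(1)\le K\le K_++o(1).$$
Choose $C_1$ such that $\cA(t+C_1w^\delta)\le-w^{\delta-1}$, and then $S$ such that
$C_1w^\delta\le S-1$. The function $\psi:=1+t+C_1w^\delta$ satisfies
$1+t\le\psi\le S$, and $\psi\le0$ at $t=-S$.

Fix $x_1\in\partial B_1$. Along a sequence $\rho\to0$, one of $K-K_-$ and $K_+-K$
is at least $D/2$ at $(x_1,-3S/2)$. Call it $\tilde K$. The operator $\cA$ is
uniformly parabolic with bounded coefficients in $B_2\setminus B_{1/2}$. The Harnack
inequality gives $\tilde K\ge c_1D-o(1)$ on $\partial B_1\times[-S,0)$. By the
maximum principle,
$$\tilde K\ge\frac{c_1D}S\psi-o(1)\quad\mbox{in }B_1\times[-S,0).$$
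This contradicts the fact that the lower limit of $\tilde K$ at $(0,0)$ is zero.
Hence $K_-=K_+$. Finally,
$$(\lambda^{1+k_0})'=-(1+k_0)J_\infty^{-1}K(a(t),t)\quad\mbox{a.e.}$$
So (3) holds with $K_*=(1+k_0)K_+/J_\infty$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}
Let $\mu\in\cD$ and $T=T(\mu)<\infty$, and let $R$ and $\lambda(t)=w(0,t)$ be as in
Section~2. We show that a rescaling of $w$ is admissible. The first step is a
one-sided bound.

\begin{lemma}\label{Lleaf}
There are $\delta,M>0$ such that
$w+Mw^{1+\delta}\ge W_{\lambda(t)}$ in $B_R\times[T/2,T)$. In particular,
$w\ge(1-C|x|^{2\delta})W_0$ there.
\end{lemma}
\begin{proof}
Set $X:=Mw^\delta$ and $\xi:=w(1+X)$. By \eqref{w},
\begin{gather*}
w^\nu\partial_t\xi=F[\xi]-X\big(1+\delta+\delta B(X)P[\xi]\big),\\
B(X):=\frac{(1+\delta)(1+X)}{(1+(1+\delta)X)^2}-\frac b{1+(1+\delta)X}.
\end{gather*}
Here $|B|+|XB'|\le C$ uniformly for $X>0$ and $\delta\in(0,1)$. Where $\xi>W_0$,
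define a smooth radial function $\Lambda>0$ by $\xi(x,t)=W_{\Lambda(x,t)}(x)$. Since
$F[W_\ell]=0$ and $\partial_\ell W_\ell=\hat J(W_\ell/\ell)$, it satisfies
\begin{equation}\label{Lam}
\partial_t\Lambda=w^{-\nu}\Delta\Lambda+e_0\,r\partial_r\Lambda-S(r,\Lambda),
\end{equation}
where $e_0$ is a smooth radial function and
$$
S(r,\ell):=\frac{w^{-\nu}X\big(1+\delta+\delta B(X)\hat P(\xi/\ell)\big)}
{\hat J(\xi/\ell)}\bigg|_{\xi=W_\ell(r)}.
$$
In this formula $w$ and $X$ are regarded as functions of $\xi$. We have
$1/(1+\delta)\le\dee\log w/\dee\log\xi\le1$. By \eqref{st1}, for small $\delta$ we
have $S>0$ and, at fixed $\ell$,
$$\frac{\partial\log S}{\partial\log\xi}\le\frac{\delta-\nu}{1+\delta}+k_0+C\delta<0.$$
Fix such a $\delta$, which does not depend on $M$. Then $\partial_rS\le0$.

By Lemma~\ref{Lgrad}, $w\ge c$ on the parabolic boundary of $B_R\times[T/2,T)$, and
we can take $M$ so large that $r^{-1}\partial_r\xi>1/n$ there. Then $\xi>W_0$ at
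$t=T/2$. Since $r^{-1}\partial_rW_\ell<1/n$, the function
$\psi:=r^{-1}\partial_r\Lambda$ is positive on the parabolic boundary wherever it is
defined. As long as $\xi>W_0$ in $\overline{B_R}$, \eqref{Lam} gives
$$
\partial_t\psi-w^{-\nu}\Delta'\psi-e_1r\partial_r\psi-e_2\psi=-r^{-1}\partial_rS\ge0,
$$
where $e_1$ and $e_2$ are bounded on compact time intervals. Hence $\psi\ge0$, and
$\xi\ge W_{\Lambda(0,t)}\ge W_{\lambda(t)}$. This bound keeps $\xi$ strictly above
$W_0$ at all times $t<T$, so it holds throughout.
\end{proof}

The second step shows that a solution lying above $W_0$ by a definite amount on a
sphere cannot remain small at the center.

\begin{lemma}\label{Lclear}
There are $\tau,h_0>0$ with the following property. For each $h\in(0,h_0)$ there is
$\ell_h>0$ such that $v(0,\tau)\ge\ell_h$ for every smooth positive solution $v$ of
\eqref{w} in $\overline{B_1}\times[0,\tau]$ with
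$$
v>(1-h)W_0\ \mbox{ in }\overline{B_1}\times[0,\tau],\qquad
v\ge(1+2h)W_0\ \mbox{ on }\partial B_1\times[0,\tau].
$$
\end{lemma}
\begin{proof}
For $0\le t\le\tau_1$, set
$$\underline v:=(1+h)W_0-\frac hn\Big(1-\frac t{\tau_1}\Big)r^{-2k_0}.$$
Then $\underline v<v$ at $t=0$, on $\partial B_1$, and near the origin. At a first
contact point we would have $|\underline v-W_0|\le hW_0$, and hence
$r|\nabla(\underline v-W_0)|\le ChW_0$. By \eqref{ind}, $F'[W_0]W_0=1$ and
$F'[W_0]r^{-2k_0}=0$. Therefore, at that point,
$$
h-Ch^2\le F[\underline v]\le F[v]=v^\nu\partial_tv
\le\underline v^\nu\partial_t\underline v
\le\frac{Ch}{\tau_1}r^{2(\nu-k_0)}\le\frac{Ch}{\tau_1}.
$$
This is impossible if $h_0$ is small and $\tau_1$ is large, independently of $h$.
Thus $v(\tau_1)>(1+h)W_0$ in $\overline{B_1}$.

For $\tau_1\le t\le\tau:=\tau_1+1$, set instead $\underline v:=(1+h)W_{\ell(t)}$,
where $\ell(t)^{1+k_0}=\epsilon(t-\tau_1)$. If $\epsilon=\epsilon(h)$ is small, then
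$\underline v<(1+2h)W_0$ on $\partial B_1$, and
$$
\underline v^\nu\partial_t\underline v\le CW_\ell^{\nu-k_0}\ell^{k_0}\ell'
\le C\epsilon<h=F[\underline v].
$$
Again there is no first contact, and $v(0,\tau)\ge\ell(\tau)$.
\end{proof}

\begin{proposition}\label{Penter}
Let $\epsilon>0$. For every sufficiently small $\rho>0$, the rescaled solution
$\rho^{-2}w(\rho x,\rho^{2(1+\nu)}t)$, with blow-up time $T_\rho$, is
$\epsilon$-admissible on $[t_0,T_\rho)$ for a sequence of times $t_0\to T_\rho$.
\end{proposition}
\begin{proof}
For $t_j\to T$ and $\rho_j\to0$, set
$w_j(x,t):=\rho_j^{-2}w(\rho_jx,t_j+\rho_j^{2(1+\nu)}t)$, $t\le0$.

\step1 Assume that $\lambda(t_j)/\rho_j^2\to0$. By Lemma~\ref{Lleaf} and (F2), a
subsequence of $w_j^{-1/(p-m)}$ converges locally uniformly in
$(\R^N\setminus\{0\})\times(-\infty,0]$. The corresponding limit satisfies
$W_0\le w_\infty\le\infty$.

Suppose that $w_\infty\not\equiv W_0$. By the strong maximum principle, equality at
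one point implies equality for all $x\ne0$ at that time and at all earlier times.
Hence $w_\infty>W_0$ in $(\R^N\setminus\{0\})\times[t',0]$ for some $t'<0$. Define
$r_1$ by $\tau r_1^{2(1+\nu)}=|t'|$. For some $h\in(0,h_0)$ and all large $j$, we
have $w_j\ge(1+2h)W_0$ on $\partial B_{r_1}\times[t',0]$, and $w_j>(1-h)W_0$ in
$\overline{B_{r_1}}\times[t',0]$ by Lemma~\ref{Lleaf}. Lemma~\ref{Lclear} gives
$\lambda(t_j)/\rho_j^2=w_j(0,0)\ge r_1^2\ell_h$, a contradiction.

So $w_\infty\equiv W_0$, and the convergence is smooth by (F2). In other words,
\begin{equation}\label{outer}
\sum_{i=0}^2|x|^{i-2}|\nabla^i(w(t)-W_0)|\to0\quad\mbox{as}\quad
|x|+(T-t)+\frac{\lambda(t)}{|x|^2}\to0.
\end{equation}

\step2 Choose $t_j\to T$ such that $\lambda(t)\ge\lambda(t_j)$ for
$t\in[T/2,t_j]$, and let $\rho_j^2=\lambda(t_j)$. By Lemma~\ref{Lleaf}, any limit
of $w_j$ satisfies $w_\infty\ge W_1$ in $\R^N\times(-\infty,0]$ and
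$w_\infty(0,0)=W_1(0)$. The strong maximum principle gives $w_\infty\equiv W_1$.
Thus $w_j(0)\to W_1$ in $C^2_{\rm loc}(\R^N)$.

By \eqref{outer} and \eqref{Winf}, there are $\rho_0,M_0>0$ such that
$$
\sum_{i=0}^2(\lambda(t_j)+|x|^2)^{\frac i2-1}
|\nabla^i(w(t_j)-W_{\lambda(t_j)})|\le\epsilon
$$
for $M_0\rho_j\le|x|\le\rho_0$ and large $j$. The convergence just proved gives the
same bound for $|x|\le M_0\rho_j$ and large $j$. This is the initial condition of
admissibility. For fixed small $\rho$ and large $j$, the condition on the annulus
for $t\ge t_j$ follows from \eqref{outer} and \eqref{lam}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Definition~\ref{D1} is invariant under scaling, up to a positive factor in $L$. By
Proposition~\ref{Penter} we may assume that $w$ is $\epsilon_0$-admissible on some
$[t_0,T)$. Here $a(t)=0$. Estimates \eqref{tr1} and \eqref{tr2} give property (2)
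of Definition~\ref{D1}. Letting $t\to T$ in them, we get
$w(x,T)=(1+O(|x|^{2\delta_0}))W_0(x)$. With Lemma~\ref{Lgrad}, this gives property
(1). Since $\|u(t)\|_\infty=\lambda(t)^{-1/(p-m)}$, Proposition~\ref{Pfine}-(3)
gives property (3), where $L$ is a positive multiple of
$K_*^{-\gamma}\in(0,\infty]$.
\end{proof}

\section{Proof of Theorem~\ref{T3}}
Let $\mu\in\cD$ and $T=T(\mu)<\infty$. By Proposition~\ref{Penter} and scaling, we
may assume that
\begin{equation}\label{norm}
\mu\ge c\ \mbox{ in }B_9,\qquad
w\mbox{ is $(\epsilon_0/2)$-admissible on }[t_0,T)\mbox{ for some }t_0>0.
\end{equation}
A tilde marks the objects associated with $\tilde\mu\in L^\infty_+$. By (F2)--(F4),
\begin{equation}\label{conv}
\tilde w\to w\ \mbox{ in }C^\infty_{\rm loc}(B_6\times(0,T))\quad\mbox{as }
\|\tilde\mu-\mu\|_\infty\to0.
\end{equation}

\begin{lemma}\label{Lpers}
Assume \eqref{norm}. For every small $\tau>0$, the following holds if
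$\|\tilde\mu-\mu\|_\infty$ is small enough. With $t_1:=\min\{\tilde T,T+\tau\}$, the
solution $\tilde w$ is $\epsilon_0$-admissible on $[t_0,t_1)$, with the same $\ell$
as $w$. Moreover, $\tilde u$ is bounded in $\{|x|\ge1/2\}\times(0,t_1)$, and all
derivatives of $\tilde w$ are bounded in $A\times[t_0,t_1)$, uniformly in $\tau$ and
$\tilde\mu$.
\end{lemma}
\begin{proof}
Let $[t_0,t_2)\subset[t_0,t_1)$ be the maximal interval on which $\tilde w$ is
$\epsilon_0$-admissible. By \eqref{conv} we may assume that $t_2>T-\tau$. By
\eqref{tr1} there is $M_0=M_0(N,m,p)$ such that, on $\partial B_{1/2}$, we have
$u\le M_0$ for $t\in[t_0,T)$ and $\tilde u\le M_0$ for $t\in[t_0,t_2)$. Fix
$\tau_0\in(0,T-t_0)$ such that the spatially constant solution starting from $2M_0$
stays below $3M_0$ for a time $2\tau_0$. Let $\tau\le\tau_0$.

The function $\tilde u$ lies below the radially nonincreasing solution with datum
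$\mu+\|\tilde\mu-\mu\|_\infty$. By (F4), $\tilde u$ is therefore uniformly bounded
for $t\le T-\tau_0$, and $\tilde u(T-\tau_0)\le2M_0$ outside $B_{1/2}$. Comparison
outside $B_{1/2}$ gives $\tilde u\le3M_0$ there for $t\in[T-\tau_0,t_2)$. By (F2) and
(F3), the derivatives of $\tilde w$ are uniformly bounded in $A\times[t_0,t_2)$.
Hence, as $\tilde\mu\to\mu$,
$$
\|\tilde w(t)-W_0\|_{C^2(A)}\le\epsilon_0/2+C\tau+o(1)\quad\mbox{for }t\in[t_0,t_2).
$$
If $C\tau<\epsilon_0/4$, this forces $t_2=t_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
\step1 We prove (1). Since $L(\mu)<\infty$, we have $K_*>0$. By
Proposition~\ref{Pfine}-(3), we can choose the scale and $t_0$ in \eqref{norm} so
that, in addition, $-\partial_tw\ge2c_1>0$ in $\overline{B_2}\times[t_0,T)$.

Let $\tau$ be small and $\tilde\mu$ close to $\mu$. By \eqref{conv} and the bound on
$\partial_t^2\tilde w$ in Lemma~\ref{Lpers}, $-\partial_t\tilde w\ge c_1$ on the
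parabolic boundary of $B_2\times[t_0,t_1)$. Comparison with the subsolution of
Proposition~\ref{Pfine}-(1) gives $-\partial_t\tilde w\ge c\tilde w^{-k_0}$. Hence
\begin{equation}\label{dec}
(\tilde\lambda^{1+k_0})'\le-c_2\quad\mbox{a.e.\ in }(t_0,t_1),
\end{equation}
with $c_2$ independent of $\tilde\mu$. For fixed $t\in(t_0,T)$ this implies
$t_1\le t+\tilde\lambda(t)^{1+k_0}/c_2$. Letting $\tilde\mu\to\mu$ and then
$t\to T$, we find that $\limsup t_1\le T$. So $t_1=\tilde T$ for $\tilde\mu$ close to
$\mu$, and $\tilde T\to T$.

Since $\tilde u$ is bounded outside $B_{1/2}$, (F1) shows that
$\tilde\lambda(t)=\|\tilde u(t)\|_\infty^{-(p-m)}$ for $t$ near $\tilde T$, and that
$\tilde\lambda(t)\to0$. As in the proof of Theorem~\ref{T2},
Proposition~\ref{Pfine} shows that the blow-up is quasi-stationary at a point
$\tilde a_*$. The coefficient is finite by \eqref{dec}. Finally, $\tilde a(t)\to0$
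for each fixed $t\in(t_0,T)$ by \eqref{conv}, so $\tilde a_*\to0$ by \eqref{astar}.

\step2 We turn to (2). The function $T_s:=T(s\mu)$ is nonincreasing in $s$, and it is
finite for large $s$ by (B)-(1). Thus $\{T_s<\infty\}$ is a half-line, on which $T_s$
is differentiable a.e. By (1), the subset where $L(s\mu)<\infty$ is open. It suffices
to show that this subset contains every point of differentiability. We may assume
that the point is $s=1$ and that \eqref{norm} holds.

Let $u_s$, $w_s$, and $\lambda_s$ correspond to $s\mu$. By Lemma~\ref{Lpers} there is
$s_0>1$ such that, for $s\in[1,s_0]$, $w_s$ is $\epsilon_0$-admissible on
$[t_0,T_s)$ with uniform bounds. For $1\le s<s+\epsilon\le s_0$, set
$$
d:=\frac{u_{s+\epsilon}-u_s}\epsilon\ge0,\qquad
z:=\frac{w_s-w_{s+\epsilon}}\epsilon.
$$
We claim that $z\ge c$ on the parabolic boundary of $B_2\times[t_0,T_{s+\epsilon})$,
with $c$ independent of $s$ and $\epsilon$.

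For $t\le t_0$ we have $\partial_td\ge\Delta(e_0d)$ in the sense of distributions,
with $0\le e_0\le C$ and $d(0)=\mu$. The function $\chi:=(9-|x|^2)_+^3$ satisfies
$\Delta\chi\ge-C\chi$. Testing with $\chi$, we obtain
$\int d(x,t_0/2)\chi\,\dee x\ge c$. By (F2) and (F3), $d$ solves a uniformly parabolic
linear equation with uniformly bounded coefficients in $B_5\times(t_0/4,t_0]$ and in
$\{1<|x|<5\}\times(t_0/4,T_{s+\epsilon})$. The Harnack inequality gives $d\ge c$ in
$\overline{B_2}\times[3t_0/4,t_0]$, and then on
$\partial B_2\times[t_0,T_{s+\epsilon})$. Since $u_{s+\epsilon}\le C$ on these sets,
the claim follows.

\step3 Fix $s\in[1,s_0)$ and $t\in(t_0,T_s)$, and let $\epsilon\to0$. By (F2)--(F4),
$z$ solves a linear equation in $\overline{B_2}\times[t_0,t]$ whose coefficients
converge uniformly to those of the operator $\cL$ of $w_s$. The strict subsolution in
Proposition~\ref{Pfine}-(1) is therefore a subsolution of this equation for small
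$\epsilon$. By Step~2, $z(0,t)\ge c\lambda_s(t)^{-k_0}$. Consequently,
$$
\limsup_{\epsilon\to+0}
\frac{\lambda_{s+\epsilon}(t)^{1+k_0}-\lambda_s(t)^{1+k_0}}\epsilon\le-c_3,
$$
where $c_3>0$ does not depend on $s$ or $t$. Since $\lambda_s(t)$ is nonincreasing in
$s$, integration gives
$$
\lambda_1(t)^{1+k_0}\ge c_3(s-1)\quad\mbox{for }s\in(1,s_0),\ t\in(t_0,T_s).
$$
Letting $t\to T_s$, we see that $T_s<T_1$ and $\lambda_1(T_s)^{1+k_0}\ge c_3(s-1)$.
Differentiability at $s=1$ gives $T_1-T_s\le C(s-1)$ for $s$ close to $1$. Hence
$$K_*=\lim_{s\to1+0}\frac{\lambda_1(T_s)^{1+k_0}}{T_1-T_s}\ge\frac{c_3}C>0,$$
that is, $L(\mu)<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Let ${\mathcal O}$ be the union of the open neighborhoods given by
Theorem~\ref{T3}-(1). By Theorem~\ref{T3}-(2), it is nonempty, and every $\mu\in\cD$
with $T(\mu)<\infty$ is a limit of data $s_j\mu\in{\mathcal O}$ with $s_j\to1$.
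\end{proof}

\end{document}
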